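\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\XX}{\mathfrak X}
\newcommand{\id}{\mathrm{id}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{On Analytic Rigidity of Siegel Disks and Cremer Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Fix two rational maps $f$ and $g$ of degree at least $2$, with indifferent fixed points $p$ and $p'$. How much of $f$ is remembered by its dynamics near $p$? Here are three ways of answering ``essentially everything'':

\smallskip
({\bf A}) ``If $p$ is a Cremer or a parabolic point, every conformal germ which conjugates $(f,p)$ to $(g,p')$ is an algebraic function.''

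({\bf B}) ``If $p$ is the center of a Siegel disk $\Delta$, a conjugacy from $\Delta$ to a Siegel disk of $g$ either is algebraic or cannot be continued analytically to any point of $\partial\Delta$.''

({\bf C}) ``A conformal map which is only assumed to respect the \emph{shape} of the Siegel disk or of a hedgehog at $p$ is algebraic, and conjugates an iterate of $f$ to an iterate of $g$.''
\smallskip

Special cases of ({\bf A}) are known. Lomonaco and Mukherjee \cite{LM} treated parabolic germs of unicritical polynomials. Avila, Cheraghi and Eliad \cite{ACE} showed that for a dense set of irrational $\theta$, the only germs commuting with $Q_\theta:z\mapsto e^{2\pi i\theta}z+z^2$ are its iterates. We know of no earlier general result on ({\bf B}) or ({\bf C}). We prove the three statements in all degrees, with no arithmetic condition.

\medskip\noindent
{\bf Theorems 3.1 and 5.3.} \emph{Statements \emph{({\bf A})} and \emph{({\bf B})} are true. When the conjugacy is algebraic, $f$ and $g$ have the same degree and are factors of a single rational map. Statement \emph{({\bf C})} is true for conformal maps which send $p$ to $p'$ and are defined near the closed Siegel disk or the hedgehog.}
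\medskip

For rotation numbers of bounded type, an arbitrarily short piece of the boundary already carries this information.

\medskip\noindent
{\bf Theorem 7.2.} \emph{Let $\Delta$ be a fixed Siegel disk of $f$ of bounded type, and $\Delta'$ any fixed Siegel disk of $g$. Let $\psi$ be a conformal map defined near one point of $\partial\Delta$, which sends $\Delta$ into $\Delta'$ and $\partial\Delta$ into $\partial\Delta'$. Then $\psi$ is algebraic, and $\psi\circ f^a=g^b\circ\psi$ near that point for some $a,b\ge1$.}
\medskip

Recall that a fixed point with multiplier $\lambda=e^{2\pi i\theta}$ is \emph{parabolic} if $\theta$ is rational. For irrational $\theta$ it is either the center of a \emph{Siegel disk}, the maximal domain on which $f$ is conformally a rotation, or a \emph{Cremer point}. For polynomials, the first alternative is now known to hold exactly when $\theta$ is a Brjuno number \cite{DLZ}. Near a Cremer point the role of the disk is played by the \emph{hedgehogs} of P\'erez-Marco \cite{PM2}, which are invariant continua on which $f$ is injective.

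When $\theta$ has bounded type, $\partial\Delta$ is a quasicircle through a critical point. This is due to Douady, Ghys, Herman and Shishikura for quadratic polynomials, to Zakeri \cite{Za} for cubics, to Shishikura for all polynomials, and to Zhang \cite{Zh} for rational maps. These curves resemble one another closely. For quadratic-like maps with the same such $\theta$, McMullen \cite{Mc} showed that they are $C^{1+\alpha}$-conformally equivalent. Theorem 7.2 says that this universality stops short of analyticity. In Zakeri's family of cubic Siegel polynomials, any arc of $\partial\Delta$ determines the cubic, apart from one explicit pair (Theorem 8.3).

Nothing of the sort holds for arbitrary germs. P\'erez-Marco \cite{PM1} constructed Cremer germs with uncountable centralizers. For a rational map, we show that the iterates have finite index in the centralizer (Theorem 4.1). For \emph{every} Cremer polynomial $Q_\theta$, they are the whole centralizer (Theorem 8.2).

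Known local-to-global principles for rational maps start from a set with expanding dynamics. Buff and Epstein \cite{BE} use a conjugacy on the Julia set. Inou \cite{In} uses a conjugacy between polynomial-like restrictions. Dujardin, Favre and Gauthier \cite{DFG} and Ji and Xie \cite{JX} use a conformal equivalence between open pieces of Julia sets. No such set is at our disposal here.

Our first tool comes from Inou's paper. He attaches to a local conjugacy a Riemann surface with a self-map, and uses chaotic dynamics to show that the surface is not hyperbolic. We observe that an indifferent point can replace the chaotic dynamics, and that it also excludes transcendental solutions. Statement ({\bf C}) needs further ideas, since no conjugacy is given at the outset.

The paper is arranged as follows. Section 2 introduces the space of curve germs, with a criterion for a surface to be the sphere. Section 3 deduces ({\bf A}) and ({\bf B}). Section 4 studies centralizers by means of critical orbits. In Section 5 we show that $f$ cannot be conjugate to the inverse of $g$, and we obtain ({\bf C}). Section 6 proves that a bounded type boundary never looks affine under magnification, and Section 7 uses this to prove the rigidity of arcs. Section 8 makes the results explicit for quadratic and cubic polynomials.

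\section{A Space of Analytic Curves}

Throughout, $f^n$ is the $n$-th iterate of $f$, and $J(f)$ is the Julia set. We use the standard theory of rational maps as in \cite{Mi}.

\medskip\noindent
{\bf Definition (The Space of Germs).} Let $\XX$ be the set of all irreducible germs of analytic curves at points of $\Ch\times\Ch$. Each germ has an injective holomorphic parametrization by a disk. Assigning to each point of the disk the germ of the curve there gives a chart. Distinct germs have disjoint charts by the identity principle, so each component of $\XX$ is a Riemann surface. The two coordinates define holomorphic maps $\pi_1,\pi_2:\XX\to\Ch$.
\medskip

If $\varphi$ is a conformal germ, we write $X_\varphi$ for the component containing its graph. It contains the graphs of all meromorphic continuations of $\varphi$, and neither $\pi_1$ nor $\pi_2$ is constant on it.

\begin{lem}\label{cover}
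Let $u,v$ be nonconstant rational maps. Then $u\times v$ acts holomorphically on $\XX$. It sends each component onto a component, as a branched covering of degree at most $\deg u\cdot\deg v$.
\end{lem}

\begin{proof}
The map $u\times v$ is finite, so it sends irreducible germs to irreducible germs. If $C$ is the curve underlying a chart, the preimage of the chart in $\XX$ is the normalization of $(u\times v)^{-1}(C)$. This maps properly onto the chart, with degree at most $\deg u\cdot\deg v$.
\end{proof}

\begin{lem}[Removable Punctures]\label{punct}
Let $F$ be a rational map of degree at least $2$, and let $X\subset\Ch$ have finite complement and satisfy $F(X)\subset X$. Let $\pi$ be a nonconstant meromorphic function on $X$ with $\pi\circ F=f\circ\pi$. If $f$ has an indifferent fixed point $p$, then $\pi$ is rational.
\end{lem}

\begin{proof}
The punctures form a finite backward invariant set, so they are exceptional points of $F$. After passing to second iterates, each puncture has a local coordinate $z$ in which $F(z)=z^k$, with $k\ge2$.

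Suppose $\pi$ has an essential singularity at $z=0$. The backward orbit of $p$ is infinite, so by Picard's theorem $\pi$ takes a value in this orbit at some small $z\ne0$. Applying an iterate of $F$, we find a small $z_1\neq0$ with $\pi(z_1)=p$. Put
$$w_n=\pi\big(e^{2\pi i/k^n}z_1\big).$$
Then $f^n(w_n)=\pi(F^n(z_1))=p$. In a coordinate near $p$ we have $0<|w_n-p|\le Ck^{-n}$ for large $n$.

Choose a disk $\DD(p,\delta)$ on which $f$ is injective and $|f'|\le3/2$. Then $f^n$ is injective on $\DD(p,\delta(2/3)^n)$. For large $n$ this disk contains both $p$ and $w_n$, a contradiction.
\end{proof}

\begin{prop}[Recognizing the Sphere]\label{sphere}
Let $f$ have an indifferent fixed point. Let $X$ be a connected Riemann surface, and let $\pi:X\to\Ch$ be a nonconstant holomorphic map whose image meets $J(f)$. Let $F_n:X\to X$ be holomorphic maps, each of finite valence, with
$$\pi\circ F_n=f^{a_n}\circ\pi,\qquad a_n\to\infty .$$
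Assume one of the following:
\begin{enumerate}
\item[(i)] the $F_n$ have a common fixed point, with multipliers of modulus $1$;
\item[(ii)] $F_n(x)\to x$ for at least three points $x$.
\end{enumerate}
Then $X$ is a sphere with at most two punctures, $\pi$ and the $F_n$ extend to rational maps, and $\deg F_n=\deg f^{a_n}$.
\end{prop}

\begin{proof}
No subsequence of $(F_n)$ converges locally uniformly to a self-map of $X$. Otherwise a subsequence of $(f^{a_n})$ would converge near a point of $J(f)$. This is impossible, because high iterates of any open set meeting $J(f)$ cover $J(f)$. In view of (i) or (ii) and Montel's theorem, $X$ is not hyperbolic.

If $X$ is compact, then $\deg F_n=\deg f^{a_n}\ge2$. On a torus, $F_n$ would be an expanding affine map. The finite set $\pi^{-1}(p)$ would then contain a repelling cycle, and $p$ would be repelling. So $X$ is the sphere.

Otherwise $X$ is $\CC$ or $\CC^*$. The $F_n$ have finite valence, hence are rational. Automorphisms of $\CC$ or $\CC^*$ satisfying (i) or (ii) have a convergent subsequence, so some $F_n$ has degree at least $2$. By Lemma \ref{punct}, $\pi$ is rational, and the equality of degrees follows.
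\end{proof}

\section{Algebraicity of Local Conjugacies}

\noindent
{\bf Definition.} A germ at $p$ \emph{reaches the Julia set} if it has a meromorphic continuation along some path from $p$ to a point of $J(f)$.
\medskip

If $p$ is a Cremer or parabolic point, then $p\in J(f)$ and every germ has this property. If $p$ is the center of a Siegel disk $\Delta$, it means that the germ can be continued to at least one point of $\partial\Delta$. Algebraic germs always reach the Julia set.

\begin{thm}[Local Conjugacies are Algebraic]\label{alg}
Let $\varphi:(\Ch,p)\to(\Ch,p')$ be a conformal germ which reaches the Julia set and satisfies $\varphi\circ f=g\circ\varphi$. Then there are rational maps $F,\pi_1,\pi_2$ and a fixed point $x_0$ of $F$, not critical for $\pi_1$ or $\pi_2$, such that
$$\pi_1\circ F=f\circ\pi_1,\qquad \pi_2\circ F=g\circ\pi_2,\qquad \pi_1(x_0)=p,\qquad \varphi\circ\pi_1=\pi_2\ \text{ near }x_0 .$$
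In particular, $\varphi$ is algebraic and $\deg f=\deg g$.
\end{thm}

\begin{proof}
Let $X=X_\varphi$, and let $x_0\in X$ be the germ of the graph at $(p,p')$. The map $f\times g$ fixes $x_0$. By Lemma \ref{cover} it restricts to a map $F:X\to X$ of finite valence, which satisfies the first two equations. Both projections are local isomorphisms at $x_0$, so $x_0$ is an indifferent fixed point of $F$. By hypothesis, $\pi_1(X)$ meets $J(f)$.

Proposition \ref{sphere}, applied to the iterates of $F$, shows that $F$ and $\pi_1$ are rational and $\deg F=\deg f$. Lemma \ref{punct}, applied to $g$, shows that $\pi_2$ is rational.
\end{proof}

This proves ({\bf A}) and ({\bf B}). We record the two cases separately.

\begin{cor}
The degree of a rational map is an invariant of the analytic conjugacy class of its germ at a Cremer or parabolic fixed point. A conformal conjugacy between two fixed Siegel disks of rational maps either is algebraic or has the boundary of the disk as its natural boundary. \qed
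\end{cor}

\section{Centralizers}

Let $Z(f,p)$ be the set of conformal germs at $p$ which fix $p$, commute with $f$, and reach the Julia set. By Theorem \ref{alg}, these are exactly the algebraic germs fixing $p$ and commuting with $f$, so they form a group. For a Cremer or parabolic point, $Z(f,p)$ is the full analytic centralizer. For a Siegel disk, it consists of the rotations of the disk which can be continued to some boundary point.

\begin{thm}[Finiteness of Symmetries]\label{cent}
The central subgroup $\{f^n:n\in\ZZ\}$ has finite index in $Z(f,p)$.
\end{thm}

\begin{proof}
Let $\varphi\in Z(f,p)$, and take $F,\pi_1,\pi_2$ from Theorem \ref{alg}, with $g=f$. The image $\Gamma$ of $(\pi_1,\pi_2)$ is an irreducible algebraic curve containing the graph of $\varphi$.

Since $F$ has an indifferent fixed point, it is not postcritically finite. Let $y$ be a critical point of $F$ with infinite forward orbit. The points of a backward orbit of $y$ are distinct. So there are $m\ge0$ and $x\in F^{-m}(y)$ such that $x$ is critical for neither $\pi_1$ nor $\pi_2$.

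The map $f^{m+1}\circ\pi_i=\pi_i\circ F^{m+1}$ is critical at $x$. Hence $c_i=f^{l_i}(\pi_i(x))$ is a critical point of $f$ for some $0\le l_i\le m$. The irreducible curve
$$\Gamma'=(f^{l_1}\times f^{l_2})(\Gamma)$$
contains the points $(f^n(c_1),f^n(c_2))$ for all $n\ge0$. There are infinitely many of them, so $\Gamma'$ is determined by the pair $(c_1,c_2)$. Thus $\Gamma'$ belongs to a finite list of curves which depends only on $f$.

The graph of $f^{l_2}\circ\varphi\circ f^{-l_1}$ is a branch of $\Gamma'$ at $(p,p)$. Each curve in the list has finitely many branches there, so there are finitely many cosets.
\end{proof}

\section{On Reversing the Direction of Time}

Suppose $\psi^{-1}\circ g\circ\psi$ belongs to $Z(f,p)$. By Theorem \ref{cent}, one of its iterates is a power of $f$, but the exponent could be negative. In that case $X_\psi$ has no evident self-map. We will produce one on a quotient.

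\begin{lem}\label{quot}
Let $\beta_n:X\to X_n$ be nonconstant holomorphic maps of connected Riemann surfaces, with $\beta_{n+1}$ constant on the fibers of $\beta_n$. Suppose a nonconstant holomorphic map $\pi:X\to\Ch$ is constant on the fibers of every $\beta_n$. Write $x\sim x'$ if $\beta_n(x)=\beta_n(x')$ for some $n$.

Then $X/\!\sim$ is a Riemann surface, and the quotient map is holomorphic. Near each point of $X\times X$, the relation $\sim$ coincides with the relation defined by a single $\beta_n$.
\end{lem}

\begin{proof}
Points with different images under $\pi$ have neighborhoods with disjoint images in the quotient. So let $\pi(x)=\pi(x')$. Choose disks $W\ni x$ and $W'\ni x'$ which $\pi$ maps onto the same disk, as $t\mapsto t^e$ and $t'\mapsto t'^{e'}$. The curve $\{\pi(w)=\pi(w')\}$ in $W\times W'$ has finitely many irreducible components. They all pass through $(x,x')$ and are otherwise disjoint.

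The set $\{\beta_n(w)=\beta_n(w')\}$ is an analytic subset of this curve. It has no isolated point, because $\beta_n$ is open. It is therefore a union of components, and it is independent of $n$ for large $n$.

If $x\not\sim x'$ this union is empty, so the quotient is Hausdorff. If $x\sim x'$ it projects onto $W$ and $W'$, so the quotient map is open. For $x=x'$ and $W=W'$ it is the orbit relation of a finite group of rotations of $t$, which provides a chart.
\end{proof}

\begin{prop}[No Reversal]\label{rev}
There is no conformal germ $\psi:(\Ch,p)\to(\Ch,p')$ such that $g\circ\psi\circ f=\psi$, the germ $\psi$ reaches $J(f)$, and $\psi^{-1}$ reaches $J(g)$.
\end{prop}

\begin{proof}
Suppose $\psi$ exists. Put $\alpha=f\times\id$ and $\beta=\id\times g$, two commuting maps of $\XX$. Let $X_0=X_\psi$, and let $x_0$ be the germ of the graph at $(p,p')$. The identity
$$(f(z),\psi(z))=\big(f(z),\,g(\psi(f(z)))\big)$$
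says that $\alpha(x_0)=\beta(x_0)$. Hence $\alpha$ and $\beta$ both map $X_n=\beta^n(X_0)$ onto $X_{n+1}$, as finite branched coverings.

Apply Lemma \ref{quot} to the maps $\beta^n:X_0\to X_n$ and to $\pi_1$. Let $q:X_0\to Y$ be the quotient map. We can write $q=q_1\circ\beta$ and $\pi_1=\pi\circ q$, with $q_1:X_1\to Y$ and $\pi:Y\to\Ch$ holomorphic.

Two points $x,x'$ have the same image under $q_1\circ\alpha$ if and only if $\alpha(\beta^nx)=\alpha(\beta^nx')$ for some $n$. Consequently there is a holomorphic map $A:Y\to Y$ with
$$A\circ q=q_1\circ\alpha,$$
and its valence is at most $\deg f$. It satisfies $\pi\circ A=f\circ\pi$ and fixes $q(x_0)$, where $\pi$ is a local isomorphism. By Proposition \ref{sphere}, $Y$ is a sphere with at most two punctures, and $A$ is rational of degree $d=\deg f$.

Let $\mu$ be the measure of maximal entropy of $g$. It has no atoms, its support is $J(g)$, and $g^*\mu=d'\mu$, where $d'=\deg g$ \cite{Ly}. Here the pull-back of a measure is defined locally, on sets where the map is injective. Let $m_n$ be the locally finite measure $\pi_2^*\mu$ on $X_n$. Then
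$$\alpha^*m_{n+1}=m_n,\qquad \beta^*m_{n+1}=d'\,m_n ,$$
and $m_0\ne0$ because $\psi^{-1}$ reaches $J(g)$.

Since $m_0$ is a pull-back under each $\beta^n$, the last assertion of Lemma \ref{quot} shows that $m_0=q^*\nu$ for a nonzero locally finite measure $\nu$ on $Y$. From $q=q_1\circ\beta$ we get $q_1^*\nu=m_1/d'$. Therefore $q^*A^*\nu=\alpha^*m_1/d'=m_0/d'$, that is,
$$A^*\nu=\nu/d' .$$
The punctures of $Y$ are exceptional points of $A$. Removing small forward invariant neighborhoods of them leaves a compact set $K\subset Y$ with $A^{-1}(K)\subset K$ and $0<\nu(K)<\infty$. But then
$$\nu(A^{-1}(K))=d'\,(A^*\nu)(A^{-1}(K))=dd'\,\nu(K)>\nu(K),$$
a contradiction.
\end{proof}

We now recall the definition from \cite{PM2}. Let $U$ be a Jordan domain around a Cremer point, such that the germ and its inverse are univalent near $\overline U$. The associated \emph{hedgehog} is the component, containing the fixed point, of the set of points whose full orbits stay in $\overline U$. Biswas \cite{Bi} proved that two non-linearizable germs with a common irrationally indifferent fixed point and a common hedgehog commute.

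\begin{thm}[The Shape Determines the Map]\label{shape}
Let $\psi:(\Ch,p)\to(\Ch,p')$ be a conformal germ. Assume one of the following:
\begin{enumerate}
\item[(a)] $p$ and $p'$ are Cremer points, and $f$ and $\psi^{-1}\circ g\circ\psi$ have a common hedgehog;
\item[(b)] $p$ and $p'$ are the centers of Siegel disks $\Delta$ and $\Delta'$, and $\psi$ extends to a conformal map of a neighborhood of $\overline\Delta$ with $\psi(\Delta)=\Delta'$.
\end{enumerate}
Then $\psi$ is algebraic, and $\psi\circ f^a=g^b\circ\psi$ for some $a,b\ge1$.
\end{thm}

\begin{proof}
The germ $\tilde g=\psi^{-1}\circ g\circ\psi$ belongs to $Z(f,p)$. In case (a) this is the theorem of Biswas. In case (b), $\tilde g$ is a rotation of $\Delta$ and is holomorphic near $\overline\Delta$. In both cases $\psi$ reaches $J(f)$ and $\psi^{-1}$ reaches $J(g)$.

By Theorem \ref{cent}, $\tilde g^b=f^a$ for some $b\ge1$ and $a\in\ZZ$. We have $a\neq0$, since $g^b\ne\id$. Proposition \ref{rev}, applied to $f^{|a|}$ and $g^b$, excludes $a<0$. So $a\ge1$, and Theorem \ref{alg} applies to $f^a$ and $g^b$.
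\end{proof}

\section{Tangent Maps of a Bounded Type Boundary}

From now through Section 7, $\Delta$ is a fixed Siegel disk of $f$ whose rotation number $\theta$ has bounded type. By \cite{Zh}, $\Delta$ is a quasidisk and $\partial\Delta$ contains a critical point of $f$. We may assume $\partial\Delta\subset\CC$.

Compose the linearizing map $\DD\to\Delta$ with $s\mapsto e^{2\pi is}$, and call the result $h$. It is continuous on the closed upper half-plane, it satisfies $f(h(s))=h(s+\theta)$, and it induces a quasisymmetric homeomorphism $\RR/\ZZ\to\partial\Delta$.

\medskip\noindent
{\bf Definition (Tangent Maps).} A \emph{tangent map} is a locally uniform limit on $\RR$ of maps
\begin{equation}\label{tangent}
s\longmapsto\frac{h(s_n+\ell_ns)-h(s_n)}{h(s_n+\ell_n)-h(s_n)},\qquad s_n\in\RR,\quad \ell_n\to0^+ .
\end{equation}

By quasisymmetry, every sequence (\ref{tangent}) has a convergent subsequence, and the tangent maps form a compact family of embeddings $\RR\to\CC$. This family is closed under further rescalings of the form (\ref{tangent}).

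The next proposition is in the spirit of the work of Graczyk and Jones \cite{GJ} on the roughness of these curves. We give a direct proof of the form we need. It uses the Schwarz lemma in slit domains, a familiar device in renormalization theory.

For a short open interval $J\subset\RR/\ZZ$, let $\Omega_J$ be the sphere minus the arc $\partial\Delta\smallsetminus h(J)$. Let $z_J$ be the image under $h$ of the midpoint of $J$, and let $\varphi_J:\DD\to\Omega_J$ be a Riemann map with $\varphi_J(0)=z_J$. Put $r_J=\operatorname{diam}h(J)$. For $a\notin\partial\Delta$, let $\omega_a(J)$ be the harmonic measure of $h(J)$ seen from $a$. We need three standard estimates for quasicircles (see \cite{Po}).
\begin{enumerate}
\item[(Q1)] If $|z-z_J|\le Mr_J$ and $\operatorname{dist}(z,\partial\Delta)\ge r_J/M$, then $|\varphi_J^{-1}(z)|\le t(M)<1$.
\item[(Q2)] If $J'\subset J$, then $\omega_a(J')\le C_a(|J'|/|J|)^\gamma\,\omega_a(J)$, where $\gamma>0$.
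\item[(Q3)] $-\log|\varphi_J^{-1}(a)|\le C_a\,\omega_a(J)$.
\end{enumerate}
The first expresses that both sides of a quasicircle are uniform domains. The second is the quasisymmetry of harmonic measure. For the third, note that the Green function $-\log|\varphi_J^{-1}|$ vanishes on $\partial\Delta\smallsetminus h(J)$ and is at most $C+\log^+(r_J/|z-z_J|)$ on $h(J)$. Integrating against $\omega_a$ and using (Q2) gives (Q3).

\begin{prop}[The Boundary is Never Affine]\label{wiggle}
The identity is not a tangent map.
\end{prop}

\begin{proof}
Suppose the maps (\ref{tangent}) converge to the identity. Since $\theta$ has bounded type, we may change $\ell_n$ by a bounded factor and assume $\ell_n=1/N$, where $N=N_n$ is the denominator of a convergent of $\theta$. Then $N\theta$ is within $1/N$ of an integer. The points $i\theta$, $0\le i<N$, cut the circle into gaps of lengths between $1/(2N)$ and $2/N$. Fix a small $\varepsilon>0$. The constants below depend on neither $\varepsilon$ nor $n$.

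\smallskip
\emph{Step 1: a chain of intervals.} Let $h(c)$ be a critical point of $f$. Let $V\subset\RR/\ZZ$ be the finite set of parameters of the critical values lying on $\partial\Delta$. Choose $0\le i_0<N$ so that $w=c+(i_0+1)\theta$ is within $2/N$ of $s_n$.

Consider $\#V+1$ consecutive open intervals of length $\varepsilon/N$, starting at $w$. For each $v\in V$, their union contains at most one of the points $v+i\theta$, $0\le i<N$. So one of these intervals, say $J_0$, contains no such point. Put $J_i=J_0-i\theta$. Then:
\begin{enumerate}
\item[$\bullet$] $J_i\cap V=\emptyset$ for $0\le i<N$;
\item[$\bullet$] $J_{i_0+1}$ is within $(\#V+1)|J_0|$ of $c$;
\item[$\bullet$] $J_0$ and $J_N$ are within $4/N$ of $s_n$.
\end{enumerate}

\emph{Step 2: pulling back.} For $i<N$, let $t_i\le1$ be the largest radius for which $\varphi_{J_i}(\DD(0,t_i))$ contains no critical value of $f$. Only the finitely many critical values off $\partial\Delta$ can lie in $\Omega_{J_i}$. The intervals of length $1/(2N)$ concentric with the $J_i$, $i<N$, are disjoint. So (Q2) and (Q3) give
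$$\sum_{i<N}-\log t_i\le C\varepsilon^\gamma .$$
On $\varphi_{J_i}(\DD(0,t_i))$ there is a univalent branch of $f^{-1}$ sending $z_{J_i}$ to $z_{J_{i+1}}$. It takes values in $\Omega_{J_{i+1}}$, because $f$ maps the slit of $\Omega_{J_{i+1}}$ onto the slit of $\Omega_{J_i}$. We obtain univalent maps
$$u_i=\varphi_{J_{i+1}}^{-1}\circ f^{-1}\circ\varphi_{J_i}:\DD(0,t_i)\to\DD,\qquad |u_i(\zeta)|\le|\zeta|/t_i .$$
For small $\varepsilon$, the composition $u=u_{N-1}\circ\dots\circ u_0$ is therefore defined on $\DD(0,1/2)$.

\smallskip
\emph{Step 3: a definite contraction.} Near $h(c)$ there is a conformal map $\iota\ne\id$ of finite order, fixing $h(c)$, with $f\circ\iota=f$. Since $f$ is injective on $\Delta$, the map $\iota$ sends the nearby part of $\Delta$ off $\overline\Delta$.

Choose $z\in\Delta$ whose distances to $h(c)$ and to $\partial\Delta$ are both comparable to $r_{J_{i_0+1}}$. The point $\iota(z)$ has the same two properties. The image of a branch of $f^{-1}$ cannot contain both $z$ and $\iota(z)$. By (Q1), $u_{i_0}$ omits a point of modulus at most some constant $t<1$. Hence $|u_{i_0}'(0)|\le(1-\kappa)/t_{i_0}$ for a constant $\kappa>0$. Fixing $\varepsilon$ small enough, we get, for all large $n$,
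\begin{equation}\label{contr}
|u'(0)|\le(1-\kappa)e^{C\varepsilon^\gamma}\le1-\kappa/2 .
\end{equation}

\emph{Step 4: the limit.} Normalize $\Omega_{J_0}$ and $\Omega_{J_N}$ by the affine maps which send the endpoints of $h(J_0)$, respectively $h(J_N)$, to $-1$ and $1$. By our assumption and quasisymmetry, both domains converge in the sense of Carath\'eodory to $\CC\smallsetminus\{x\in\RR:|x|\ge1\}$. So their Riemann maps, suitably rotated, have the same limit.

Our branch of $f^{-N}$ sends $h(s)$ to $h(s-N\theta)$. In the normalized coordinates, each of its limits is thus the identity on a real interval around $0$. It follows that $|u'(0)|\to1$, contradicting (\ref{contr}).
\end{proof}

\section{Rigidity of Boundary Arcs}

Let $\Delta'$ be a fixed Siegel disk of $g$, with arbitrary rotation number $\theta'$. Define $h'$ on the open upper half-plane in the same way as $h$. Let $\psi$ be conformal on a neighborhood $U$ of a point of $\partial\Delta$, and suppose
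\begin{equation}\label{hyp}
\psi(U\cap\Delta)\subset\Delta',\qquad\psi(U\cap\partial\Delta)\subset\partial\Delta' .
\end{equation}
We may assume that $\psi$ takes finite values.

On a small half-disk based on an interval $I\subset\RR$, there is a holomorphic map $\sigma$ into the upper half-plane with
$$h'\circ\sigma=\psi\circ h .$$
By (\ref{hyp}), $\operatorname{Im}\sigma$ tends to $0$ along $I$. So $\sigma$ extends across $I$ by reflection, with $\sigma'>0$ on $I$. The same formula extends $h'$ continuously to $\sigma(I)$.

\begin{lem}\label{affine}
The map $\sigma$ is affine.
\end{lem}

\begin{proof}
Otherwise $\sigma''\ne0$ on an interval $I_0\Subset I$. Choose $j\ge1$ so that $j\theta$ is congruent mod $1$ to a very small $\delta$. The function $\sigma(s-\delta)-\sigma(s)$ is strictly monotone on the middle half of $I_0$. Since the multiples of $\theta'$ are dense mod $1$, there are $k\ge1$ and a point $s_0$ of this middle half with
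$$\sigma(s_0-\delta)-k\theta'\equiv\sigma(s_0)\pmod 1 .$$
Thus $\tau(s)=\sigma^{-1}(\sigma(s-\delta)-k\theta')$, with the appropriate lift, fixes $s_0$. Its multiplier is $m=\sigma'(s_0-\delta)/\sigma'(s_0)$. We have $m\neq1$, and $m\to1$ as $\delta\to0$.

Put $z_0=h(s_0)$. For $s>s_0$ close to $s_0$ we have $h(\tau(s))=T(h(s))$, where
$$T=\psi^{-1}\circ g^{-k}\circ\psi\circ f^{-j}$$
and the inverse branches are chosen continuously along the arc. So $T$ is given along the arc by a convergent Puiseux series:
$$T(z)-z_0=\mu\,(z-z_0)^{\rho}(1+o(1)),\qquad\mu\ne0,\quad\rho>0 .$$
By quasisymmetry, $|T(z)-z_0|$ is comparable to $|z-z_0|$ on the arc, so $\rho=1$.

Let $H$ be a tangent map obtained with $s_n=s_0$. Then $H(ms)=\mu H(s)$ for $s>0$. Since $H(1)=1$, this gives
$$H(m^is)=H(m^i)H(s),\qquad i\in\ZZ,\ s>0 .$$
Now let $\delta\to0$, and pass to a limit $H_\infty$ of the corresponding tangent maps. The groups $\{m^i\}$ become dense in $(0,\infty)$, so $H_\infty(ts)=H_\infty(t)H_\infty(s)$ for all $s,t>0$. As $H_\infty$ is continuous and injective, $H_\infty(s)=s^a$ for some complex $a\ne0$. Rescaling $H_\infty$ at $s=1$ shows that the identity is a tangent map. This contradicts Proposition \ref{wiggle}.
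\end{proof}

\begin{thm}[An Arc Determines the Map]\label{arc}
Let $\theta$ be of bounded type, and let $\psi$ satisfy $(\ref{hyp})$. Then $\psi$ is algebraic, and there are $a,b\ge1$ such that
$$\psi\circ f^a=g^b\circ\psi\ \text{ near the given boundary point},\qquad \deg f^a=\deg g^b .$$
If $\deg f=\deg g$ and $\theta=\theta'$, then $\psi$ is the continuation of a conformal conjugacy $\Delta\to\Delta'$.
\end{thm}

\begin{proof}
By Lemma \ref{affine}, $\sigma(s)=\alpha s+\beta$ with $\alpha>0$ and $\beta$ real. Let $I_1\Subset I$ be an interval around the parameter of the given point. Choose positive integers $k_n$ and real numbers $t_n\to0$ with $\alpha t_n\equiv k_n\theta'\pmod1$. Note that $t_n\neq0$.

For large $n$, the map $\psi^{-1}\circ g^{k_n}\circ\psi$ is holomorphic near $h(I_1)$. On the side of $\Delta$ it equals $h(s)\mapsto h(s+t_n)$. So this rotation of $\Delta$ belongs to $Z(f,p)$.Let $\nu$ be the index in Theorem \ref{cent}. Then $\nu t_n\equiv a_n\theta\pmod1$ for integers $a_n$, and necessarily $|a_n|\to\infty$. Put $b_n=\nu k_n$. By the identity principle, near each point of $h(I_1)$ we have
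$$\psi\circ f^{a_n}=g^{b_n}\circ\psi\quad\text{if }a_n>0,\qquad\qquad \psi=g^{b_n}\circ\psi\circ f^{|a_n|}\quad\text{if }a_n<0 .$$
The backward orbit along $\partial\Delta$ of a critical point is dense in $\partial\Delta$. Hence $f^{|a_n|}$ has a critical point on $h(I_1)$ for large $n$. Since $\psi$ is conformal, the second alternative is then impossible.

So $F_n=f^{a_n}\times g^{b_n}$ sends the germ of the graph of $\psi$ over $h(s)$, for $s\in I_1$, to its germ over $h(s+\nu t_n)$. Thus $F_n$ maps $X_\psi$ to itself, and condition (ii) of Proposition \ref{sphere} holds. It follows that $\pi_1$ and $F_n$ are rational. By Lemma \ref{punct}, so is $\pi_2$. Hence $\psi$ is algebraic and $\deg f^{a_n}=\deg F_n=\deg g^{b_n}$.

If $\deg f=\deg g$, then $a_n=b_n$. If also $\theta=\theta'$, the small numbers $\nu t_n$ and $\alpha\nu t_n$ are congruent mod $1$, so $\alpha=1$. Then $\psi$ continues the conjugacy $h(s)\mapsto h'(s+\beta)$.
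\end{proof}

Taking $\psi=\id$ gives the following.

\begin{cor}
Suppose two rational maps have fixed Siegel disks which coincide near a common boundary point, and one of the rotation numbers has bounded type. Then the two maps have a common iterate. \qed
\end{cor}

\noindent
{\bf Remark.} Bounded type is used only in Sections 6 and 7. We do not know whether a single boundary arc determines the map for other rotation numbers. For those, Theorem \ref{shape} needs the whole closed disk together with its center.

\section{Quadratic and Cubic Polynomials}

For polynomials, the correspondences of Theorem \ref{alg} can be listed. We use two results from the theory of polynomial decompositions. Let $F,f,\pi$ be nonconstant polynomials with $\pi\circ F=f\circ\pi$, and put $d=\deg F\geq2$ and $n=\deg\pi$.
\begin{enumerate}
\item[(R1)] If $d$ divides $n$, then $\pi=\pi'\circ F$ for a polynomial $\pi'$ (Engstrom \cite{En}). It follows that $\pi'\circ F=f\circ\pi'$.
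\item[(R2)] If $n\ge2$ and $\gcd(d,n)=1$, then after affine changes of coordinate in the source and the target of $\pi$, either $F$ is $\pm$ a Chebyshev polynomial, or
$$\pi(z)=z^n,\qquad F(z)=z^sR(z^n),\qquad f(z)=z^sR(z)^n,$$
where $R$ is a polynomial and $\gcd(s,n)=1$ (Inou \cite{In}; see also \cite{Pa}).
\end{enumerate}
Put $O_b(z)=z(z^2+b)$ and $E_b(z)=z(z+b)^2$. The map $z\mapsto z^2$ semiconjugates $O_b$ to $E_b$.

\begin{lem}\label{poly}
In Theorem \ref{alg}, let $f$ and $g$ be polynomials of degree $2$ or $3$, and let $\lambda=f'(p)$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $\varphi=L\circ f^k$, where $k\in\ZZ$ and $L$ is an affine conjugacy from $f$ to $g$;
\item[(b)] up to order and affine conjugacy, $(f,p)$ and $(g,p')$ are $(O_b,\sqrt{1-b})$ and $(E_b,1-b)$, where $b=(3-\lambda)/2$.
\end{enumerate}
\end{lem}

\begin{proof}
The finite sets $\pi_i^{-1}(\infty)$ are completely invariant under $F$. Since $F$ has an indifferent fixed point, it is not conjugate to a power map or to $\pm$ a Chebyshev polynomial. In particular it has at most one exceptional point. Placing that point at $\infty$ makes $F,\pi_1,\pi_2$ polynomials.

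By (R1), $\pi_i=\pi_i'\circ F^{k_i}$, where $\deg\pi_i'$ is prime to $d$ and $x_0$ is not critical for $\pi_i'$. So
$$\varphi=\pi_2'\circ(\pi_1')^{-1}\circ f^{k_2-k_1}.$$
In (R2) we must have $\deg R\ge1$ and $s+n\deg R=d$. This is impossible for $d=2$. For $d=3$ it forces $n=2$ and $s=1$. So each $\pi_i'$ is either affine, or quadratic with $F$ conjugate to some $O_b$. In the quadratic case, the critical point of $\pi_i'$ is the center of symmetry of $F$.

If $\pi_1'$ and $\pi_2'$ have the same degree, it follows that $\pi_2'=L\circ\pi_1'$ with $L$ affine, which is case (a). Otherwise $x_0$ is a nonzero fixed point of $O_b$. Then $x_0^2=1-b$ and $\lambda=O_b'(x_0)=3-2b$, which is case (b).
\end{proof}

Now let $\theta$ be any irrational number and $\lambda=e^{2\pi i\theta}$. Following \cite{Za}, write a cubic with a fixed point of multiplier $\lambda$ as
$$P_c(z)=\lambda z\Big(1-\tfrac12\big(1+\tfrac1c\big)z+\tfrac1{3c}z^2\Big),\qquad c\in\CC^* .$$
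Its critical points are $1$ and $c$. Two such cubics $P_c$ and $P_{c'}$ are linearly conjugate exactly when $c+1/c=c'+1/c'$.

For $(E_b,1-b)$, the critical points $-b/3$ and $-b$, seen from the fixed point, have ratio $\lambda/3$. So this pair corresponds to $c+1/c=\lambda/3+3/\lambda$. For $(O_b,\sqrt{1-b})$, the critical points are $\pm\sqrt{-b/3}$, and the same computation gives $c+1/c=4-6/\lambda$. These two values are equal only for $\lambda=3$ or $9$, so they differ in our case.

\begin{thm}[Centralizers in Low Degree]
For every irrational $\theta$, the group $Z(Q_\theta,0)$ consists of the iterates of $Q_\theta$. The same is true of $P_c$ when $c\neq-1$, and $Z(P_{-1},0)$ is generated by $P_{-1}$ and $z\mapsto-z$. In particular, no Cremer germ $Q_\theta$ has an analytic iterative root of order at least $2$.
\end{thm}

\begin{proof}
Case (b) of Lemma \ref{poly} cannot occur when $(f,p)=(g,p')$. So every element is an iterate composed with a linear map $L$ that commutes with the polynomial. Comparing leading coefficients gives $L=\id$ in degree $2$ and $L=\pm\id$ in degree $3$. Finally, $P_c$ is odd only when $c=-1$. An iterative root of $Q_\theta$ would commute with $Q_\theta$, so it would be an iterate, which is impossible.
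\end{proof}

\begin{thm}[Analytic Classification of the Cubic Family]
For $c,c'\in\CC^*$, consider the condition
\begin{equation}\label{cond}
c'\in\{c,1/c\}\qquad\text{or}\qquad\Big\{c+\frac1c,\ c'+\frac1{c'}\Big\}=\Big\{\frac\lambda3+\frac3\lambda,\ 4-\frac6\lambda\Big\}.
\end{equation}
\begin{enumerate}
\item[(a)] If $0$ is a Cremer point of $P_c$, the germs of $P_c$ and $P_{c'}$ at $0$ are analytically conjugate if and only if $(\ref{cond})$ holds.
\item[(b)] If $0$ is the center of a Siegel disk of $P_c$, some conjugacy to $P_{c'}$ at $0$ can be continued to a boundary point of the disk if and only if $(\ref{cond})$ holds.
\item[(c)] If $\theta$ has bounded type, the Siegel disks of $P_c$ and $P_{c'}$ at $0$ are conformally equivalent near some pair of boundary points, in the sense of $(\ref{hyp})$, if and only if $(\ref{cond})$ holds.
\end{enumerate}
\end{thm}

\begin{proof}
If (\ref{cond}) holds, there is an algebraic conjugacy. It is either linear or, in affine coordinates, a branch of $z\mapsto z^{2}$ or of its inverse. It reaches the Julia set, and in case (c) it is conformal near all but finitely many boundary points.

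Conversely, in (a) and (b) condition (\ref{cond}) follows from Theorem \ref{alg} and Lemma \ref{poly}. The last assertion of Theorem \ref{arc} reduces (c) to (b).
\end{proof}

\end{document}
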